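\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\bn}{\boldsymbol \nu}
\newcommand{\X}{\boldsymbol X}
\newcommand{\Y}{\boldsymbol Y}
\newcommand{\x}{\boldsymbol x}
\newcommand{\y}{\boldsymbol y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The sharp uniqueness range for poorly integrable solutions\\
of the advection-diffusion equation}
\author{Claude}
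\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to borderline cases, how integrable a distributional solution of the advection-diffusion equation with a divergence-free Sobolev vector field must be in order to be unique. The answer covers all space and time exponents and all orders of differentiability between $0$ and $1$. For fields in $L^1_tW^{1,p}_x$ and solutions in $L^\infty_tL^q_x$, uniqueness holds if and only if $1/p+1/q\le1$. The DiPerna-Lions condition, which is now known not to be optimal for the continuity equation, is therefore optimal as soon as diffusion is present. In fact diffusion can destroy uniqueness: for the fields we construct, every integrable solution of the continuity equation is Lagrangian, while uniqueness fails for every positive diffusivity.

\medskip
\noindent{\bf R\'esum\'e.}
Nous d\'eterminons, aux cas limites pr\`es, l'int\'egrabilit\'e qui assure l'unicit\'e des solutions distributionnelles de l'\'equation d'advection-diffusion pour un champ de Sobolev \`a divergence nulle. En pr\'esence de diffusion, la condition de DiPerna-Lions est optimale. Nous construisons des champs pour lesquels l'unicit\'e a lieu sans diffusion et tombe en d\'efaut pour toute diffusivit\'e strictement positive.
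\end{abstract}

\section{Introduction and statement of the main result}

This note concerns the integrability that a solution of the Cauchy problem
\begin{equation}\label{e:pde}
\begin{cases}
\partial_t u+\diver(\bb u)=\kappa\Delta u\\
u(0,\cdot)=u_0
\end{cases}
\qquad\text{in $\mathcal D'([0,1)\times\T^n)$}
\end{equation}
needs in order to be determined by its initial datum. Here $n\ge2$, $\T^n=\R^n/\mathbb Z^n$, $\kappa\ge0$, and the vector field $\bb$ is always divergence-free. A \emph{solution} is a function $u\in L^1$, of arbitrary sign, such that $\bb u\in L^1$ and \eqref{e:pde} holds. We write $L^rL^q$ for $L^r((0,1);L^q(\T^n))$, and $q'$ for the conjugate exponent of $q$.

We start from the case $\kappa=0$. For $\bb\in L^1W^{1,p}$, DiPerna and Lions~\cite{DPL} proved uniqueness in $L^\infty L^q$ under the condition
\begin{equation}\label{e:DL}
\frac1p+\frac1q\le1 ,
\end{equation}
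which makes their commutator integrable. Caravenna and Crippa~\cite{CC1} asked whether uniqueness survives with less integrability, and proposed to show directly that solutions are Lagrangian. The statement announced in~\cite{CC1} is contradicted by an example in~\cite{MSz2}. It was corrected in~\cite{CC2}, under a hypothesis on forward-backward integral curves. Their question has now been answered. Colombo and Sorella~\cite{CS} and Huysmans~\cite{Huy} proved uniqueness whenever
\begin{equation}\label{e:inviscid}
\frac1p+\frac1q\le1+\frac1{nq},\qquad (p,q)\ne(n,1),
\end{equation}
extending a result of Bru\`e, Colombo and De Lellis~\cite{BCDL} for nonnegative solutions. Above this line uniqueness fails~\cite{BCK}.

For $\kappa>0$ the picture has remained incomplete. The proof of DiPerna and Lions is not affected by the Laplacian, so \eqref{e:DL} is still sufficient (see also~\cite{LBL}). Uniqueness is also classical for fields that are subcritical for the parabolic scaling. For $\bb\in L^2L^p$, Bonicatto, Ciampa and Crippa~\cite{BCC} proved it in $L^\infty L^q$ when $1/p+1/q\le1/2$, and left the range $1/2<1/p+1/q\le1$ open. On the negative side, the convex integration schemes of~\cite{MSz1,MSa} can absorb the Laplacian as an error. They give non-uniqueness in $L^\infty L^q$, with $\bb\in L^\infty W^{1,p}$, when $1/p+1/q>1+1/n$ and $q'<n$. For solutions that are less integrable in time see~\cite{ChLu}. Examples of a different nature are due to Moerschell and Sorella~\cite{MoSo}, for bounded solutions and $\bb\in L^sL^\infty$ with $s<2$, and to Cheskidov and Liu~\cite{ChLi}, who use the diffusion within a frequency cascade.

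One might expect diffusion only to help, so that \eqref{e:inviscid} would remain sufficient for $\kappa>0$. We show that this is false and we find the correct range. Given $s,p,r,q\in[1,\infty]$, set
\begin{equation}\label{e:Sigma}
\Sigma:=\max\Big\{\frac\beta s+\frac kp\ :\ 0\le\beta\le2,\quad 0\le k\le n,\quad \frac\beta{r'}+\frac k{q'}\le2\Big\}.
\end{equation}

\begin{theorem}\label{T:main}
Let $n\ge2$, $0\le\theta\le1$ and $s,p,r,q\in[1,\infty]$.
\begin{enumerate}
\item[(i)] Assume $\Sigma<1+\theta$. Then for every $\bb\in L^sW^{\theta,p}$, every $\kappa>0$ and every $u_0\in L^1$, problem \eqref{e:pde} has at most one solution in $L^rL^q$.
\item[(ii)] Assume $\Sigma>1+\theta$ and $(r,q)\ne(\infty,\infty)$. Then there is a field $\bb\in L^sW^{\theta,p}\cap L^1W^{1,1}$, smooth outside a compact negligible set, with the following two properties.
\begin{enumerate}
\item[(a)] For every $\kappa>0$, the solutions of \eqref{e:pde} in $L^rL^q$ with $u_0=0$ form an infinite-dimensional space.
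\item[(b)] For $\kappa=0$ and every $u_0\in L^1$, any solution $u\in L^1((0,1)\times\T^n)$ of \eqref{e:pde} is Lagrangian, and hence unique.
\end{enumerate}
\end{enumerate}
\end{theorem}

For solutions that are bounded in time, \eqref{e:Sigma} becomes
\begin{equation}\label{e:Sigmainf}
\Sigma=\frac2s+\min\{n,2q'\}\Big[\frac1p-\frac1{sq'}\Big]_+\qquad(r=\infty).
\end{equation}
In the settings of~\cite{DPL} and of~\cite{BCC} the borderline can be included.

\begin{corollary}\label{C:iff}
Let $n\ge2$ and $\kappa>0$.
\begin{enumerate}
\item[(i)] Let $p,q\in[1,\infty]$. Solutions of \eqref{e:pde} are unique in $L^\infty L^q$ for every $\bb\in L^1W^{1,p}$ if and only if $\frac1p+\frac1q\le1$.
\item[(ii)] Let $p,q\in[1,\infty)$. Solutions of \eqref{e:pde} are unique in $L^\infty L^q$ for every $\bb\in L^2L^p$ if and only if $\frac2p+\frac1q\le1$.
\end{enumerate}
\end{corollary}

\begin{remark}
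Thus the entire gain from \eqref{e:DL} to \eqref{e:inviscid} is lost for any $\kappa>0$, including the case $p>n$, $q=1$. Boundedness of the field in time does not restore it: for $\bb\in L^\infty W^{1,p}$ the threshold is $p=\min\{q',n/2\}$.
\end{remark}

\begin{remark}
Part (i) goes beyond both \eqref{e:DL} and the subcritical range $2/s+n/p<1+\theta$. For instance, let $n=3$ and $\bb\in L^2H^1$, the regularity of a Leray solution of the Navier-Stokes equations. Then uniqueness in $L^\infty L^q$ holds for $q>3/2$ and may fail for $q<3/2$. Condition \eqref{e:DL} asks for $q\ge2$, and \eqref{e:inviscid} for $q\ge4/3$.
\end{remark}

\begin{remark}\label{r:cont}
If $r=\infty$, the solutions that we construct belong to $C([0,1];L^q)$. The field can then also be taken in $L^1L^{q'}$, so that $\bb u\in L^1$ by H\"older's inequality. If $s=\infty$, the field belongs to $C([0,1];W^{\theta,p})$. We do not treat the equality $\Sigma=1+\theta$ beyond Corollary~\ref{C:iff}, and our counterexamples are neither autonomous fields nor bounded solutions.
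\end{remark}

\medskip

Here is the idea behind \eqref{e:Sigma}. Consider a Cantor set $K$ in space-time which, seen at scale $R$, occupies a fraction $R^\beta$ of the times and, at those times, a fraction $R^k$ of the space. We build a field with two trajectories leaving each point of $K$. To separate them faster than diffusion mixes them, the field must be slightly larger than $1/R$ at scale $R$. This is compatible with $L^sW^{\theta,p}$ when $\beta/s+k/p>1+\theta$. We then send a positive unit mass along one trajectory and a negative one along the other, so that no source is left on $K$. Without diffusion the result is only a singular measure. With diffusion each mass becomes a heat kernel, and the superposition has size about $R^{2-\beta-k}$ at scale $R$. It belongs to $L^rL^q$ when $\beta/r'+k/q'<2$. To prove that no other mechanism does better, we use the linear program dual to \eqref{e:Sigma}. It supplies the interpolation exponent for a bootstrap, at the end of which the commutator becomes integrable.

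Several ingredients come from earlier work. Self-similar flows that separate points go back to Aizenman~\cite{Aiz} and Depauw~\cite{Dep}, and Cantor-type Sobolev flows to Kumar~\cite{Kum} and to~\cite{BCK}. That a divergence-free drift which is singular at one point can cause non-uniqueness despite diffusion is known from Zhikov~\cite{Zhi} for steady equations and from Zhao~\cite{Zhao} for stochastic differential equations. The proof of (i) uses standard Littlewood-Paley commutator techniques~\cite{BCD}, and that of (ii)(b) uses the change of variables in the test function from~\cite{CC1}.

We collect two estimates in \S\ref{s:prelim}. The two parts of Theorem~\ref{T:main} are proved in \S\ref{s:uniq} and \S\ref{s:nonuniq}, and Corollary~\ref{C:iff} in \S\ref{s:border}.

\section{Some preliminaries}\label{s:prelim}

\begin{definition}
A regular Lagrangian flow of $\bb$ is a map $\X:[0,1]\times\T^n\to\T^n$ such that $\X(t,\cdot)$ preserves the Lebesgue measure and, for a.e.\ $\y$, the curve $\X(\cdot,\y)$ is an integral curve of $\bb$ starting at $\y$. A solution of \eqref{e:pde} with $\kappa=0$ is Lagrangian if $u(t,\X(t,\y))=u_0(\y)$ for a.e.\ $(t,\y)$.
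\end{definition}

For $\bb\in L^1W^{1,1}$ this flow exists and is unique~\cite{DPL}. About the spaces $W^{\theta,p}$, with $W^{0,p}=L^p$, we only use the inequality $\|f\|_{W^{\theta,p}}\le C\|f\|_{L^p}^{1-\theta}\|f\|_{W^{1,p}}^\theta$ and the fact that every $\bb\in L^sW^{\theta,p}$ satisfies
\begin{equation}\label{e:transl}
\bb\in L^sL^p,\qquad \|\bb(\cdot,\cdot-\y)-\bb\|_{L^sL^p}\le C|\y|^\theta\quad\text{for all $\y\in\R^n$.}
\end{equation}

Fix a real Schwartz function $\varphi$ whose Fourier transform equals $1$ on $B_1$ and is supported in $B_2$. For $j\ge0$ let $S_j$ be the convolution in space with $2^{jn}\varphi(2^j\cdot)$. Set $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. The latter has frequencies in $\mathcal A_j=\{2^{j-1}\le|\xi|\le2^{j+1}\}$. We recall Bernstein's inequalities~\cite[Lemma~2.1]{BCD}, which pass to $\T^n$ by periodization. If $f$ has frequencies in $\{|\xi|\le2^{j+3}\}$, then
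\[
\|\nabla f\|_{L^m}\le C2^j\|f\|_{L^m},\qquad
\|f\|_{L^{\tilde m}}\le C2^{jn[1/m-1/\tilde m]_+}\|f\|_{L^m}.
\]
If $f$ has frequencies in $\mathcal A_j$, then also $\|\nabla f\|_{L^m}\ge c2^j\|f\|_{L^m}$.

The first lemma is a smoothing estimate that does not depend on the drift. It rests on a nonlinear Bernstein inequality due to Danchin (see the appendix of~\cite{Dan}), whose short proof we include.

\begin{lemma}\label{L:smooth}
Let $\kappa>0$ and let $\bv\in L^1C^1$ be divergence-free. Let $f(t,\cdot)$ be a real trigonometric polynomial of fixed degree, whose coefficients are absolutely continuous in $t$ and vanish at $t=0$. Set $F=\partial_tf+\bv\cdot\nabla f-\kappa\Delta f$. Then
\begin{equation}\label{e:L1}
\|f\|_{L^\infty L^1}\le\|F\|_{L^1L^1}.
\end{equation}
Assume moreover that, for some $j\ge1$, $f$ has frequencies in $\mathcal A_j$ and $F$ has frequencies in $\{|\xi|\le2^{j+2}\}$. Then for every $\eps>0$ and $a\in[1,\infty]$
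\begin{equation}\label{e:smooth}
\|f\|_{L^aL^1}\le C(n,\kappa,\eps)\,2^{j(\eps-2/a)}\|F\|_{L^1L^1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $1<m<2$. Multiply the equation by $(f^2+\eta)^{(m-2)/2}f$, integrate, and let $\eta\downarrow0$. The transport term vanishes and we obtain
\[
\frac1m\frac d{dt}\|f\|_{L^m}^m+\kappa(m-1)\int_{\{f\ne0\}}|f|^{m-2}|\nabla f|^2\le\|F\|_{L^m}\|f\|_{L^m}^{m-1}.
\]
Dropping the second term and letting $m\downarrow1$ gives \eqref{e:L1}. For \eqref{e:smooth} fix $m$ with $n/m'\le\eps$. By the inequalities of Bernstein and H\"older,
\[
c4^j\|f\|_{L^m}^2\le\|\nabla f\|_{L^m}^2\le\|f\|_{L^m}^{2-m}\int_{\{f\ne0\}}|f|^{m-2}|\nabla f|^2 .
\]
Hence $\frac d{dt}\|f\|_{L^m}+c4^j\|f\|_{L^m}\le\|F\|_{L^m}\le C2^{j\eps}\|F\|_{L^1}$. Integrating, and using Young's inequality in time, we get \eqref{e:smooth}.
\end{proof}

The second lemma is a commutator estimate. Some care is needed because $\bb u$ is a pointwise product, and is not assumed to be controlled by the norms of its factors.

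\begin{lemma}\label{L:comm}
Let $\bb$ be divergence-free and satisfy \eqref{e:transl} with $s,p<\infty$. Let $u\in L^1$ with $\bb u\in L^1$, and assume that for some $\alpha>-\theta$
\begin{equation}\label{e:alpha}
\|\Delta_iu\|_{L^{s'}L^{p'}}\le C2^{-i\alpha}\qquad\text{for all $i\ge0$.}
\end{equation}
Let $T_j$ be either $S_j$ or $\Delta_j$, and set $F_j=S_j\bb\cdot\nabla T_ju-T_j\diver(\bb u)$.
\begin{enumerate}
\item[(i)] If $\alpha\le1-\theta$, then $\|F_j\|_{L^1L^1}\le C(1+j)2^{j(1-\theta-\alpha)}$.
\item[(ii)] If $\alpha>1-\theta$, then $\|F_j\|_{L^1L^1}\to0$ as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=v+w$ with $v=S_{j+2}u$. Since $T_ju=T_jv$ and $\diver\bb=0$,
\[
F_j=(S_j\bb-\bb)\cdot\nabla T_jv+\big[\bb\cdot\nabla T_jv-T_j(\bb\cdot\nabla v)\big]-T_j\diver(\bb w).
\]
The bracket is the integral of $(\bb(t,\x)-\bb(t,\x-\y))\cdot\nabla v(t,\x-\y)$ against the kernel of $T_j$. So the $L^1L^1$ norm of the first two terms is at most
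\begin{equation}\label{e:low}
C\eta_j\sum_{i\le j+2}2^{i(1-\alpha)},\qquad
\eta_j:=\int_{\R^n}\frac{\|\bb(\cdot,\cdot-2^{-j}\y)-\bb\|_{L^sL^p}}{(1+|\y|)^{n+2}}\,d\y .
\end{equation}
We have $\eta_j\le C2^{-j\theta}$ by \eqref{e:transl}, and $\eta_j\to0$ because $s,p<\infty$. Hence \eqref{e:low} satisfies the bound in (i) if $\alpha\le1-\theta$. If $\alpha>1-\theta$ it tends to zero; for $\theta=0$ this is because the sum is bounded and $\eta_j\to0$.

For the last term, let $\bb^M$ be obtained by truncating each component of $\bb$ at $\pm M$. It satisfies \eqref{e:transl} uniformly in $M$. As $\bb^M$ is bounded, $\bb^Mw=\sum_{i\ge j+3}\bb^M\Delta_iu$ in $L^1$. For $i\ge j+3$ the product $S_{i-3}\bb^M\,\Delta_iu$ has frequencies in $\{|\xi|\ge2^{j+1}\}$, so $T_j$ annihilates it. Therefore
\[
\|T_j\diver(\bb^Mw)\|_{L^1L^1}
\le C2^j\sum_{i\ge j+3}\|\bb^M-S_{i-3}\bb^M\|_{L^sL^p}\|\Delta_iu\|_{L^{s'}L^{p'}}
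\le C2^{j(1-\theta-\alpha)},
\]
where we used $\alpha+\theta>0$. Finally $\bb w=\bb u-\bb v\in L^1$. Thus $\bb^Mw\to\bb w$ in $L^1$ as $M\to\infty$, and the same bound holds for $T_j\diver(\bb w)$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}(i): a bootstrap on the commutator}\label{s:uniq}

\paragraph{Step 0.}
By linearity we may take $u_0=0$, and we have to show that $u=0$. We only use \eqref{e:transl}, which remains true when $s$ and $p$ are lowered. Since $\Sigma$ is continuous in $(1/s,1/p)$, we may assume $s,p<\infty$. By linear programming duality applied to the last constraint in \eqref{e:Sigma}, there is $\lambda\ge0$ such that
\begin{equation}\label{e:dual}
\Sigma=2\lambda+D,\qquad
D:=2\Big[\frac1s-\frac\lambda{r'}\Big]_++n\Big[\frac1p-\frac\lambda{q'}\Big]_+ .
\end{equation}
Set $\delta:=1+\theta-\Sigma>0$. From $\Sigma<2$ we deduce
\begin{equation}\label{e:lambda}
\lambda<1,\qquad \Big[\frac1s-\frac\lambda{r'}\Big]_+\le1-\lambda .
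\end{equation}

For $T_j\in\{S_j,\Delta_j\}$ the Fourier coefficients of $T_ju$ are absolutely continuous in time and vanish at $t=0$. With $F_j$ as in Lemma~\ref{L:comm},
\begin{equation}\label{e:Tu}
\partial_tT_ju+S_j\bb\cdot\nabla T_ju-\kappa\Delta T_ju=F_j .
\end{equation}
For $A\in\R$ we say that $H(A)$ holds if there is a constant $C$ such that
\[
\|\Delta_ju\|_{L^aL^1}\le C2^{j(2/a'-A)}\qquad\text{for all $j\ge0$ and $a\in[1,\infty]$.}
\]
The index $j=0$ plays no role here, since $\Delta_0u$ is bounded. The proof is based on the following claim.

\begin{claim}\label{c:claim}
$H(A)$ holds for some $A\in(2-\delta,2]$.
\end{claim}

\paragraph{Step 1.}
We show that $H(A)$ with $A\le2$ implies
\begin{equation}\label{e:interp}
\|\Delta_ju\|_{L^{s'}L^{p'}}\le C2^{-j\alpha},\qquad \alpha=A+\delta-1-\theta .
\end{equation}
By \eqref{e:lambda} there is $a\in[1,\infty]$ with $(1-\lambda)/a'=[1/s-\lambda/r']_+$. H\"older's inequality gives
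\[
\|\Delta_ju\|_{L^{\tilde a}L^{\tilde q}}\le\|\Delta_ju\|_{L^rL^q}^\lambda\|\Delta_ju\|_{L^aL^1}^{1-\lambda},
\qquad
\frac1{\tilde a'}=\frac\lambda{r'}+\frac{1-\lambda}{a'},\quad \frac1{\tilde q'}=\frac\lambda{q'} .
\]
The first factor is bounded uniformly in $j$, and $\tilde a\ge s'$ by the choice of $a$. Passing from $L^{\tilde q}$ to $L^{p'}$ by Bernstein's inequality costs a factor $2^{jn[1/p-\lambda/q']_+}$. Altogether
\[
\|\Delta_ju\|_{L^{s'}L^{p'}}\le C2^{j(D-(1-\lambda)A)}.
\]
Since $A\le2$, we have $(1-\lambda)A-D\ge A-\Sigma=\alpha$, which proves \eqref{e:interp}.

\paragraph{Step 2.}
We prove Claim~\ref{c:claim}. First apply \eqref{e:smooth} to $f=\Delta_ju$ with $\bv=0$ and $F=-\Delta_j\diver(\bb u)$. Since $\|F\|_{L^1L^1}\le C2^j$, we get $H(1-\delta/2)$.

Next assume $H(A)$ with $1-\delta/2\le A\le2-\delta$. The exponent in \eqref{e:interp} then satisfies $-\theta<\alpha\le1-\theta$. Lemma~\ref{L:comm}(i) with $T_j=\Delta_j$ gives
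\[
\|F_j\|_{L^1L^1}\le C(1+j)2^{j(2-A-\delta)} .
\]
Applying \eqref{e:smooth} to \eqref{e:Tu} with $\eps=\delta/4$ we find
\[
\|\Delta_ju\|_{L^aL^1}\le C(1+j)2^{j(2/a'-A-3\delta/4)} ,
\]
so $H(A+\delta/2)$ holds. The claim follows after finitely many repetitions.

\paragraph{Step 3.}
By Claim~\ref{c:claim} and Step~1, estimate \eqref{e:alpha} holds with some $\alpha>1-\theta$. We now take $T_j=S_j$. By \eqref{e:Tu}, \eqref{e:L1} and Lemma~\ref{L:comm}(ii),
\[
\|S_ju\|_{L^\infty L^1}\le\|F_j\|_{L^1L^1}\longrightarrow0\qquad\text{as $j\to\infty$.}
\]
Hence $u=0$. \qed

\section{Proof of Theorem~\ref{T:main}(ii): heat kernels along branching trajectories}\label{s:nonuniq}

\paragraph{Step 0.}
We choose the parameters. Since $\Sigma>1+\theta$, there is $(\beta,k)\in(0,2)\times(0,n)$ with $\beta/s+k/p>1+\theta$ and $\beta/r'+k/q'<2$. Move this point along the segment towards $(2,n)$, which preserves the first inequality, until it reaches either $(2,n)$ or the line $\beta/r'+k/q'=2$. In both cases $\beta+k>2$ at the endpoint; in the second case this is because $\beta,k>0$ and $(r,q)\ne(\infty,\infty)$. Stopping just before the endpoint, we find rational numbers $\beta\in(0,2)$, $k\in(0,n)$, and $\eps>0$, such that
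\begin{equation}\label{e:param}
\frac\beta s+\frac kp>1+\theta+\eps,\qquad
\frac\beta{r'}+\frac k{q'}<2-\frac{n\eps}2,\qquad
\beta+k>2+\eps .
\end{equation}
Fix $\Lambda\ge64$ so large that $\Lambda^{-\beta}\le1/4$, and such that
\[
N_t:=\Lambda^{2-\beta}\ \text{ and }\ N_x:=\Lambda^{n-k}\ \text{ are integers},\qquad
N:=N_tN_x\le(\Lambda/64)^n .
\]
The last condition can be met because $\beta+k>2$. Set
\[
R_j:=\Lambda^{-j},\qquad\tau_j:=R_j^{2+\eps}.
\]
Let $\bn_j$ be the first coordinate vector if $j$ is even and the second one if $j$ is odd. Below, $|\cdot|_\infty$ is the maximum norm, and constants may depend on $\Lambda$ and $\kappa$ but not on $j$.

\paragraph{Step 1.}
We construct the vector field. A \emph{cell} of generation $j$ will be a product $I\times Q$ of a closed interval of length $\tau_j$ and a closed cube of side $R_j$, with centre $\bc_Q$. The only cell of generation $0$ is $[0,1]\times[-\frac12,\frac12]^n$.

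Suppose that generation $j$ has been defined. In the first half of each of its intervals $I$ choose $N_t$ disjoint closed subintervals of length $\tau_{j+1}$. This is possible since $N_t\tau_{j+1}\le\tau_j/4$. In each of its cubes $Q$ choose $N$ cubes of side $R_{j+1}$ with distinct centres of the form
\begin{equation}\label{e:centres}
\bc_Q+R_{j+1}\boldsymbol m,\qquad \boldsymbol m\in(2\mathbb Z)^n,\quad|\boldsymbol m|_\infty\le\Lambda/32 .
\end{equation}
There are at least $(\Lambda/64)^n\ge N$ such points. The $N$ children of the cell $I\times Q$ are obtained by pairing each of the $N_t$ subintervals with $N_x$ of these cubes, every cube being used once.

Generation $j$ thus consists of $N^j$ cells, with \emph{pairwise disjoint cubes}. It involves $N_t^j$ pairwise disjoint intervals, each shared by $N_x^j$ cells. We record that
\begin{equation}\label{e:count}
N_t^j\tau_j\le R_j^\beta,\qquad N_x^jR_j^n=R_j^k,\qquad N^jR_j^n=R_j^{\beta+k-2}\to0 .
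\end{equation}
The points that lie in a cell of every generation form a compact negligible set $K$.

Fix a smooth $1$-periodic function $\sigma$ with $\sigma=1$ on $[\frac18,\frac38]$ and $\sigma=-1$ on $[-\frac38,-\frac18]$. Fix also $\zeta\in C_c^\infty((-\frac12,\frac12)^n)$ with $\zeta=1$ on $[-\frac38,\frac38]^n$. Define
\[
\psi_j(\y):=\frac{\zeta(\y)}\Lambda\int_0^{\Lambda\y\cdot\bn_{j+1}}\sigma,\qquad
\bv_j:=(\bn_{j+1}\cdot\nabla\psi_j)\,\bn_j-(\bn_j\cdot\nabla\psi_j)\,\bn_{j+1}.
\]
The field $\bv_j$ depends only on the parity of $j$. It is divergence-free and compactly supported in the open unit cube, and it is a shear in the middle of it:
\begin{equation}\label{e:shear}
\bv_j(\y)=\sigma(\Lambda\y\cdot\bn_{j+1})\,\bn_j\qquad\text{for $|\y|_\infty\le3/8$.}
\end{equation}
Let $h$ be smooth and nondecreasing, with $h=0$ on $(-\infty,\frac12]$ and $h=1$ on $[\frac34,\infty)$, and let $h_I(t):=h((t-\min I)/|I|)$. We set
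\[
\bb:=\sum_{j\ge0}\bb_j,\qquad
\bb_j(t,\x):=\sum_{I\times Q\text{ of generation }j}\frac{R_j}4\,h_I'(t)\,\bv_j\Big(\frac{\x-\bc_Q}{R_j}\Big).
\]
Each cell acts only during the second half of its interval, when all of its descendants have finished. In particular at most one generation acts at any given time. The field $\bb$ is divergence-free and smooth outside $K$.

We have $|\bb_j|\le CR_j^{-1-\eps}$ and $|\nabla\bb_j|\le CR_j^{-2-\eps}$. By \eqref{e:count}, for any choice of exponents,
\begin{equation}\label{e:bnorm}
\|\bb_j\|_{L^{\tilde s}W^{\tilde\theta,\tilde p}}\le CR_j^{\beta/\tilde s+k/\tilde p-1-\tilde\theta-\eps}.
\end{equation}
So by \eqref{e:param} the series converges in $L^sW^{\theta,p}$ and in $L^1W^{1,1}$.

\paragraph{Step 2.}
We describe the branching trajectories. Let $Z$ be the set of sequences $z=(I_j\times Q_j)_{j\ge0}$ in which each cell is a child of the previous one. Let $\mu$ be the probability measure on $Z$ that gives mass $N^{-j}$ to the sequences passing through any given cell of generation $j$. For $z\in Z$ write $\bc_j=\bc_{Q_j}$, and let $(t_z,\x_z)\in K$ be the point common to all of its cells. Define
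\[
\Y_z^\pm(t):=\x_z\pm\frac14\sum_{j\ge0}R_j\,h_{I_j}(t)\,\bn_j .
\]
Both curves have length at most $1$, are smooth for $t>t_z$, and tend to $\x_z$ as $t\downarrow t_z$. For $t_z<t\le1$ let $j(t,z)$ be the largest $j$ with $t\in I_j$. Since $t_z$ lies in the first half of each of the intervals,
\begin{equation}\label{e:age}
\tau_{j+1}/2\le t-t_z\le\tau_j\qquad\text{for $j=j(t,z)$.}
\end{equation}
The key property is that $\bb$ is a rigid translation near $\Y^\pm_z$, in a ball much larger than the diffusive scale $\sqrt{t-t_z}$. Set
\[
\omega(\tau):=\frac{\tau^{1/(2+\eps)}}{16\Lambda},\qquad
B_z^\pm(t):=\{\x:\ |\x-\Y_z^\pm(t)|\le\omega(t-t_z)\}.
\]

\begin{lemma}\label{L:rigid}
Let $t_z<t\le1$ and $j=j(t,z)$. Then $B_z^\pm(t)\subset Q_j$ and
\[
\bb(t,\x)=\frac d{dt}\Y_z^\pm(t)\qquad\text{for all $\x\in B_z^\pm(t)$.}
\]
If $t$ is in the first half of $I_j$, then $B_z^\pm(t)\subset Q_{j+1}$. If $t$ is in the last quarter of $I_j$, then $\pm(\x-\bc_j)\cdot\bn_j>0$ on $B_z^\pm(t)$.
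\end{lemma}

\begin{proof}
We have $h_{I_i}(t)=1$ for $i>j$ and $h_{I_i}(t)=0$ for $i<j$. Moreover $\frac d{dt}\Y_z^\pm=\pm\frac14R_jh'_{I_j}(t)\bn_j$. By \eqref{e:centres},
\[
|\x_z-\bc_{j+1}|_\infty+\frac14\sum_{i\ge j+2}R_i\le\Big(\frac1{31}+\frac1{252}\Big)R_{j+1}\le\frac{R_{j+1}}{16},
\]
and by \eqref{e:age} we have $\omega(t-t_z)\le R_{j+1}/16$. Hence every $\x\in B_z^\pm(t)$ can be written as
\begin{equation}\label{e:position}
\x=\bc_{j+1}\pm\frac{R_{j+1}}4\bn_{j+1}\pm\frac{R_j}4h_{I_j}(t)\,\bn_j+\boldsymbol w,\qquad|\boldsymbol w|_\infty\le\frac{R_{j+1}}8 .
\end{equation}
Since $|\bc_{j+1}-\bc_j|_\infty\le R_j/32$, this gives $|\x-\bc_j|_\infty\le3R_j/8$. It also gives the last two assertions, for which $h_{I_j}(t)$ equals $0$ and $1$ respectively.

Suppose that $t$ is in the first half of $I_j$. Then $\frac d{dt}\Y_z^\pm=0$ and $\x\in Q_{j+1}$. The only cells whose cubes meet $Q_{j+1}$ are $I_{j+1}\times Q_{j+1}$, its descendants and its ancestors. The ancestors have not started to act and the others have finished, so $\bb(t,\x)=0$.

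Suppose instead that $t$ is in the second half of $I_j$. Then $\bb(t,\cdot)=\bb_j(t,\cdot)$. Since $\bn_j\perp\bn_{j+1}$, \eqref{e:centres} and \eqref{e:position} give
\[
\frac{(\x-\bc_j)\cdot\bn_{j+1}}{R_{j+1}}\in\mathbb Z\pm\frac14+\Big[-\frac18,\frac18\Big].
\]
By \eqref{e:shear} we conclude that $\bb(t,\x)=\pm\frac14R_jh'_{I_j}(t)\bn_j$.
\end{proof}

\paragraph{Step 3.}
We fix $\kappa>0$ and construct solutions. Let $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For $0<\tau\le1$ consider the truncated heat kernel
\[
\Phi(\tau,\x):=(4\pi\kappa\tau)^{-n/2}e^{-|\x|^2/(4\kappa\tau)}\,\chi\Big(\frac{\x}{\omega(\tau)}\Big),
\qquad E:=(\partial_\tau-\kappa\Delta)\Phi .
\]
The error $E$ vanishes unless $\omega(\tau)/2\le|\x|\le\omega(\tau)$. Since $\omega(\tau)^2/\tau=c\,\tau^{-\eps/(2+\eps)}$,
\[
|E(\tau,\x)|\le C\tau^{-C}\exp\big(-c\,\tau^{-\eps/(2+\eps)}\big)\le C .
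\]
For the same reason $\int\Phi(\tau,\x)\,d\x\to1$ as $\tau\downarrow0$. For $t>t_z$ define
\[
U_z^\pm(t,\x):=\Phi(t-t_z,\x-\Y_z^\pm(t)),\qquad E_z^\pm(t,\x):=E(t-t_z,\x-\Y_z^\pm(t)),
\]
and extend both by zero for $t\le t_z$.

By Lemma~\ref{L:rigid} we have $\bb\,U_z^\pm=U_z^\pm\frac d{dt}\Y_z^\pm$. It follows that $\|\bb\,U_z^\pm\|_{L^1L^1}\le1$. It also follows that, for $t>t_z$, the function $U_z^\pm$ solves the equation in \eqref{e:pde} classically, with source $E_z^\pm$. As $t\downarrow t_z$ it converges to the Dirac mass at $\x_z$. Hence for every $\phi\in C_c^\infty([0,1)\times\T^n)$
\begin{equation}\label{e:U}
-\iint U_z^\pm\,(\partial_t\phi+\bb\cdot\nabla\phi+\kappa\Delta\phi)=\phi(t_z,\x_z)+\iint E_z^\pm\phi .
\end{equation}

Let $W$ be the infinite-dimensional space of real functions on $Z$ that depend on finitely many generations only. For $w\in W$ set
\[
\bar u:=\int_Zw(z)\,(U_z^+-U_z^-)\,d\mu(z),\qquad f:=\int_Zw(z)\,(E_z^+-E_z^-)\,d\mu(z).
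\]
Then $\bar u$ and $\bb\bar u$ are integrable and $f$ is bounded. The terms $\phi(t_z,\x_z)$ in \eqref{e:U} cancel, so $\bar u$ solves \eqref{e:pde} with zero initial datum and source $f$.

There is also a \emph{bounded} solution $g$ with the same datum and source. Indeed, solve the problem with the smooth field $\bb^{(j)}:=\sum_{i<j}\bb_i$. The maximum principle bounds the solution by $\|f\|_{L^\infty}$, and since $\bb^{(j)}\to\bb$ in $L^1$ we can pass to a weak-star limit. Therefore
\[
u:=\bar u-g
\]
is a solution of \eqref{e:pde} with $u_0=0$.

\paragraph{Step 4.}
We check that $u\in L^rL^q$. It is enough to estimate
\[
V_j(t,\x):=\int_{\{z\,:\ t_z<t,\ j(t,z)=j\}}(U_z^++U_z^-)(t,\x)\,d\mu(z),
\]
because $|\bar u|\le\|w\|_{L^\infty}\sum_jV_j$. The function $V_j(t,\cdot)$ vanishes unless $t$ belongs to an interval $I$ of generation $j$. In that case it is a sum over the $N_x^j$ cells $I\times Q$. By Lemma~\ref{L:rigid} each summand is supported in its own cube $Q$. By \eqref{e:age} and the bound $\|\Phi(\tau,\cdot)\|_{L^q}\le C\tau^{-n/(2q')}$, each summand has $L^q$ norm at most $CN^{-j}\tau_j^{-n/(2q')}$. Using \eqref{e:count} we get
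\begin{equation}\label{e:Vj}
\|V_j\|_{L^rL^q}\le C\,R_j^{\beta/r}\,N_x^{j/q}\,N^{-j}\,\tau_j^{-n/(2q')}
=C\,R_j^{\,2-\beta/r'-k/q'-n\eps/(2q')} .
\end{equation}
This is summable by \eqref{e:param}.

\paragraph{Step 5.}
We show that $\bar u$ is not essentially bounded if $w\ne0$. There is a number $w_0\ne0$ such that, for every large $j$, we have $w=w_0$ on all sequences through some cell $I\times Q$ of generation $j$. Let $t$ be in the last quarter of $I$.

Consider first a sequence $z$ with $t_z<t$ that does not pass through $I\times Q$. We claim that $U_z^\pm(t,\cdot)$ vanishes on $Q$. Let $i=j(t,z)$. If $i\ge j$, then $I_j=I$, and Lemma~\ref{L:rigid} places the support in $Q_j$, which is disjoint from $Q$. If $i<j$, then $I_i$ contains $I$, so $t$ is in the first half of $I_i$ and the support lies in $Q_{i+1}$. Since $t\notin I_{i+1}$, the cell $I_{i+1}\times Q_{i+1}$ is neither $I\times Q$ nor one of its ancestors. Hence $Q_{i+1}\cap Q=\emptyset$.

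If instead $z$ passes through $I\times Q$, then $t>t_z$ and $j(t,z)=j$. By Lemma~\ref{L:rigid}, $U_z^+(t,\cdot)$ is supported in the half cube
\[
Q^+:=\{\x\in Q:\ (\x-\bc_Q)\cdot\bn_j>0\},
\]
while $U_z^-(t,\cdot)$ vanishes there. For large $j$ the mass of $U_z^+(t,\cdot)$ is at least $1/2$. Thus
\[
\frac1{|Q^+|}\Big|\int_{Q^+}\bar u(t,\x)\,d\x\Big|\ge\frac{|w_0|}{N^jR_j^n}=|w_0|\,R_j^{2-\beta-k}
\]
on a set of times of positive measure. The right-hand side tends to infinity with $j$.

The map $w\mapsto\bar u$ is linear and $u-\bar u$ is bounded. Hence linearly independent functions $w$ give linearly independent solutions $u$. This proves (a).

\paragraph{Step 6.}
We prove (b). Let $\X^{(j)}$ be the flow of the smooth field $\bb^{(j)}$. Outside the cells of generation $j$ we have $\bb=\bb^{(j)}$, while inside them $\bb^{(j)}=0$. So the curve $t\mapsto(t,\X^{(j)}(t,\y))$ meets such a cell $I\times Q$ if and only if $\X^{(j)}(\min I,\y)\in Q$. The points $\y$ for which this happens for some cell form a closed set $Z_j\subset\T^n$. By incompressibility and \eqref{e:count},
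\[
|Z_j|\le N^jR_j^n\to0 .
\]
For $\y\notin Z_j$ the curve stays in the open set where $\bb=\bb^{(j)}$. It is therefore the only integral curve of $\bb$ starting at $\y$, and it coincides with $\X(\cdot,\y)$ for a.e.\ such $\y$.

Let $u$ be a solution with $\kappa=0$ and let $\Psi\in C_c^\infty([0,1)\times(\T^n\setminus Z_j))$. Define a test function $\phi$ by $\phi(t,\X^{(j)}(t,\y))=\Psi(t,\y)$. It is smooth and supported where $\bb=\bb^{(j)}$. Changing variables in the weak formulation we obtain
\[
\iint u(t,\X(t,\y))\,\partial_t\Psi(t,\y)\,d\y\,dt=-\int u_0(\y)\Psi(0,\y)\,d\y .
\]
Hence $u(t,\X(t,\y))=u_0(\y)$ a.e.\ in $(0,1)\times(\T^n\setminus Z_j)$. Letting $j\to\infty$ concludes the proof of Theorem~\ref{T:main}. \qed

\begin{proof}[Proof of the assertions in Remark~\ref{r:cont}]
If $s=\infty$, the series of smooth fields $\sum_j\bb_j$ converges in $W^{\theta,p}$ uniformly in time, so its sum is continuous.

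Let $r=\infty$, so that $q<\infty$. The endpoint in Step~0 lies on the line $\beta+k/q'=2$. We may therefore require $\beta+k/q'>1+\eps$, and then \eqref{e:bnorm} gives $\bb\in L^1L^{q'}$.

Next, multiply each $U_z^\pm$ by a continuous cutoff in $t-t_z$ that equals $0$ on $[0,\tau/2]$ and $1$ on $[\tau,1]$. This turns $\bar u$ into a continuous function. By \eqref{e:age} and \eqref{e:Vj} the change tends to zero in $L^\infty L^q$ as $\tau\downarrow0$, so $\bar u\in C([0,1];L^q)$.

Finally, $g$ is bounded and $\bb\in L^1W^{1,1}$. By the commutator lemma~\cite[Lemma~II.1]{DPL} and the $L^1$ estimate for the equation, the mollifications of $g$ form a Cauchy family in $C([0,1];L^1)$. Being bounded, $g$ belongs to $C([0,1];L^q)$.
\end{proof}

\section{Proof of Corollary~\ref{C:iff}: two borderline cases}\label{s:border}

Both conditions are necessary by Theorem~\ref{T:main}(ii) and \eqref{e:Sigmainf}. For $s=1$ we have $\Sigma>2$ exactly when $1/p>1/q'$, which forces $q<\infty$. For $s=2$ we have $\Sigma>1$ exactly when $2/p>1/q'$.

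Sufficiency in (i) is the theorem of DiPerna and Lions. Under \eqref{e:DL}, by~\cite[Lemma~II.1]{DPL}, the mollifications of a solution solve the equation up to an error that tends to zero in $L^1$. The $L^1$ estimate then gives uniqueness, for any $\kappa\ge0$.

Sufficiency in (ii) is a short consequence of parabolic regularity. It is the counterpart for signed solutions of the condition $u|\bb|^2\in L^1$ known for nonnegative ones~\cite{Por}. Let $u\in L^\infty L^q$ be a solution with $u_0=0$, and assume $2/p+1/q\le1$. Then $\bb u\in L^2L^{p'}$ with $1<p'<\infty$. By maximal regularity~\cite{HP}, the operator $\nabla(\partial_t-\kappa\Delta)^{-1}\diver$, with zero initial datum, is bounded on $L^2L^{p'}$. Hence $\nabla u\in L^2L^{p'}$ and $\diver(\bb u)=\bb\cdot\nabla u\in L^1$. The right-hand side of \eqref{e:Tu} with $T_j=S_j$ is then
\[
F_j=S_j\bb\cdot S_j\nabla u-S_j(\bb\cdot\nabla u),
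\]
which tends to zero in $L^1L^1$. By \eqref{e:L1} we conclude that $u=0$. \qed

\end{document}
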